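\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\eps{\varepsilon}
\def\B{\mathcal B}
\def\Cr{\mathcal C}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Cor}{Cor}

\begin{document}

\title{Existence of $\sigma$-finite invariant measures for smooth interval maps via inducing with general return times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $C^3$ interval map with non-flat critical points, we prove that Lebesgue measure on the set of recurrent points is equivalent to a $\sigma$-finite invariant measure. Nothing is assumed about the critical orbits. In particular, every real quadratic map that is at most finitely renormalizable and has only repelling cycles preserves a conservative, ergodic, absolutely continuous $\sigma$-finite measure. The proof shows that the reinduce time of a natural Gibbs Markov induced map has superexponential tails, provided that one counts visits to a suitable set of almost full measure instead of visits to an interval. This also gives pointwise dual ergodicity, and bounds and asymptotics for the correlation function, with no hypothesis on the reinduce time.
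\end{abstract}

\section{Introduction}

For maps preserving an infinite measure, the asymptotics of the correlation function are usually derived from operator renewal theory~\cite{MT}, a method that began with the work of Sarig~\cite{Sarig} and Gou\"ezel~\cite{Gouezel} on finite measures. It needs a set $Y$ whose \emph{first return} map is well behaved, for instance Gibbs Markov. If an interval map $f$ has a dense critical orbit, then the first return map to any interval has critical points. One has to use a \emph{general return} time $\varphi$, chosen so that $F=f^\varphi:Y\to Y$ is Gibbs Markov. The absolutely continuous $F$-invariant probability measure $\mu_0$ then gives an $f$-invariant measure
\begin{equation}\label{eq-mu}
\mu(A)=\sum_{j\ge0}\mu_0(\{\varphi>j\}\cap f^{-j}A)=\int_Y\rho_A\,d\mu_0,
\qquad \rho_A(y):=\#\{0\le j<\varphi(y):f^jy\in A\}.
\end{equation}
The function $\rho_Y$ is the \emph{reinduce time}. Bruin and Terhesiu~\cite{BT} carried operator renewal theory over to general returns under the condition
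\begin{equation}\label{eq-BT}
\int_{\{\varphi>n\}}\rho_Y\,d\mu_0\le C\mu_0(\varphi>n),\qquad n\ge0,
\end{equation}
which they verified for a family of non-Markov maps with an indifferent fixed point and no critical points.

Behind~\eqref{eq-BT} lies a more basic question. The measure~\eqref{eq-mu} could be infinite on every set of positive Lebesgue measure, and $f$ could have no absolutely continuous $\sigma$-finite invariant measure (acim) at all. Does every conservative smooth interval map have an acim? The question goes back to Martens~\cite{Martens92}, and to our knowledge it has remained open even for quadratic polynomials.

Johnson~\cite{Johnson} showed that a finite acim need not exist. An acim does exist when the critical orbits are nowhere dense~\cite{HK,Martens92}, and a finite one exists under growth conditions on the derivatives along the critical orbits, see~\cite{BRSS}. Al-Khal, Bruin and Jakobson~\cite{ABJ} constructed $S$-unimodal maps whose acim is infinite on every interval; for these maps,~\eqref{eq-BT} fails for every inducing scheme on an interval. In several neighbouring classes the answer is negative. There are smooth circle diffeomorphisms~\cite{Katznelson} and expanding $C^1$ maps~\cite{BH} without an acim, and no multicritical circle map with irrational rotation number has one~\cite{dFG}.

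In this work we show that the answer is positive for all $C^3$ interval maps with non-flat critical points. The critical points can be of any number, order and type (Theorem~\ref{thm-acim} and Corollary~\ref{cor-all}). The result comes from a substitute for~\eqref{eq-BT} that always holds (Theorem~\ref{thm-rho}): there are compact sets $A$ of almost full Lebesgue measure for which $\rho_A$ satisfies~\eqref{eq-BT} up to the square of a double logarithm. By~\cite{ABJ}, one cannot in general take $A$ with non-empty interior.

It follows that these maps are pointwise dual ergodic, and that the partial sums of the correlation function are bounded above and below in terms of the tail of $\varphi$ (Theorem~\ref{thm-sums}). The passage of pointwise dual ergodicity from a tower to the original map was studied in~\cite{BNT}; what is new here is that the required finiteness is automatic. Under the usual assumptions on the tail of $\varphi$, we also obtain expansions of the kind proved in~\cite{BT}, for observables adapted to $A$ (Theorems~\ref{thm-finite} and~\ref{thm-infinite}).

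Our tools from interval dynamics are classical. Nice intervals are due to Martens~\cite{Martens94}. The induced map is the first univalent return, as in Przytycki and Rivera-Letelier~\cite{PRL}. Children come from the Yoccoz puzzle; see~\cite{BRSS} for their use on the interval. The bounded criticality of first entry maps is a standard device, see~\cite{vSV}, and the distortion argument in the appendix follows an idea of Kozlovski~\cite{Kozlovski}.

The new step is a counting argument. Suppose that an excursion $y,fy,\dots,Fy$ passes through a typical point $x$, and that $x$ needs $n+1$ iterates of $F$ to reach $Fy$. Then $x$ follows a critical orbit during $n$ of these iterates. We show that this forces the excursion to have entered a child whose rank is exponentially large in $n$, whereas the first $n+1$ excursions of $x$ itself only enter children of rank at most $n$. An induction on the rank then bounds the number of typical points on the excursion, however long the excursion is.
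\\[2mm]
{\bf Notation:} Lebesgue measure is $m$, and $|J|$ is the length of an interval $J$. Intervals are non-degenerate. The distortion of a map $G$ on $J$ is $\sup_{x,y\in J}|DG(x)/DG(y)|$. We write $a_n\ll b_n$ for $a_n=O(b_n)$.

\section{The map and main assumptions}\label{sec-frame}

We consider a map $f:[0,1]\to[0,1]$ and a set $X\subset[0,1]$ with the following properties.
\begin{itemize}
\item[\textbf{(A0)}] Outside finitely many critical points, $f$ is $C^3$ and $Df\ne0$. Near each critical point $c$ we have $f(x)=f(c)\pm|\psi(x)|^{\ell_c}$, where $\ell_c\ge2$, $\psi$ is a $C^3$ diffeomorphism with $\psi(c)=0$, and the sign may depend on the side of $c$.
\item[\textbf{(A1)}] $X$ is a finite union of compact intervals, $f(X)\subset X$, and the set of points of $X$ whose orbit is dense in $X$ has positive Lebesgue measure.
\end{itemize}
Every non-constant real analytic map satisfies (A0). In Section~\ref{sec-examples} we explain why (A1) is the only case that needs to be considered. Until then we regard $f$ as a map of $X$. Images and preimages of null sets under $f$ are null.

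Let $\Cr$ consist of the critical points in $X$ together with the boundary points of $X$, and put $b=\#\Cr$. We call a periodic point \emph{regular} if it is hyperbolic repelling and does not lie on the forward orbit of a point of $\Cr$. The following facts are standard.
\begin{itemize}
\item[\textbf{(P1)}] There is $\gamma>0$ such that for each interval $J\subset X$ and all large $n$, we have $J\cup\dots\cup f^nJ=X$ and $|f^nJ|\ge\gamma$. If $f$ is topologically mixing on $X$, then $f^nJ=X$ for all large $n$.
\item[\textbf{(P2)}] Regular periodic points are dense in $X$.
\item[\textbf{(P3)}] There is $C_1$ such that $|J|\sup_J|Df|\le C_1|fJ|$ for every interval $J$.
\item[\textbf{(P4)}] (Koebe principle.) There is $C_0$ such that the following holds. If $f^n$ is a diffeomorphism on an open interval $P$, and $J\subset P$ is an interval with $\dist(f^nJ,\partial f^nP)\ge\tau|f^nJ|$, then the distortion of $f^n$ on $J$ is at most
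$(1+1/\tau)^2\exp\big(C_0\sum_{i<n}|f^iP|^2\big)$.
\end{itemize}
Property (P1) and the density of periodic points hold for transitive piecewise monotone maps, see~\cite[Chapter 2]{Ruette}. All periodic orbits of large period are hyperbolic repelling~\cite{MMS}, and the points of bounded period form a nowhere dense set; this gives (P2). Property (P3) is immediate from (A0). For (P4), see~\cite[Sections IV.1--IV.3]{dMvS}. The squares appear because $f$ is locally the composition of a $C^3$ diffeomorphism and a map with non-positive Schwarzian derivative, so it contracts cross-ratios on $P$ at most by a factor $e^{-C|P|^2}$.

\section{The induced map $F=f^\varphi$}\label{sec-induced}

An open interval $U\subset X\setminus\Cr$ is \emph{nice} if $f^n(\partial U)\cap U=\emptyset$ for all $n\ge0$. A \emph{pullback} of order $n\ge0$ is a component $P_0$ of $f^{-n}U$. Its \emph{chain} is $P_0,\dots,P_n=U$, where $P_i$ is the pullback of order $n-i$ containing $f^iP_0$. The pullback and its chain are \emph{univalent} if no $P_i$ meets $\Cr$. In that case $f^n:P_0\to U$ is a diffeomorphism. For nice $U$ we have:
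\begin{equation}\label{eq-nest}
\text{if pullbacks $P,P'$ of orders $n\le n'$ intersect, then $P'\subset P$.}
\end{equation}
Indeed, otherwise $P'$ contains a point of $\overline P\setminus P$, which $f^n$ sends to $\partial U$ and $f^{n'}$ sends to $U$.

Let $W$ be a pullback of order $s$, and let $t\ge0$ be minimal with $f^tx\in W$. For the chain of the pullback of order $t+s$ containing $x$,
\begin{equation}\label{eq-disjoint}
P_0,\dots,P_t=W\text{ are pairwise disjoint.}
\end{equ}
Indeed, if $P_i$ meets $P_{i'}$ with $i<i'\le t$, then $f^ix\in P_{i'}$ by~\eqref{eq-nest}, so $x$ enters $W$ at time $i+t-i'<t$.

An \emph{end} of a pullback $P$ is an interval $J\subset P$ that has an endpoint outside $P$. The next lemma is proved in the appendix.

\begin{lemma}\label{lemma-U}
There is a nice interval $U$ with $|U|<\gamma$ and the following properties.
\begin{itemize}
\item[a)] Every univalent chain satisfies $\sum_i|P_i|^2\le2$. If $P$ is a univalent pullback and $P'\subset P$ is a pullback of higher order, then $|P'|\le|P|/2$.
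\item[b)] Every interval in $X$ contains a univalent pullback of positive order. If $f$ is topologically mixing, it contains two such pullbacks whose orders differ by $1$.
\item[c)] There are $\delta>0$ and $n_0$ such that for each end $J$ of $U$ there is $k\ge0$ as follows: the intervals $J,\dots,f^kJ$ avoid $\Cr$, at most $n_0$ of them meet $U$, the distortion of $f^k$ on $J$ is at most $2$, and $|f^kJ|\ge\delta$.
\end{itemize}
\end{lemma}

From now on, pullbacks are pullbacks of this interval $U$. By (P1), their lengths tend to zero uniformly as the order tends to infinity. Fix a univalent pullback $Y$ with $\overline Y\subset U$, and let $r_Y$ be its order.

We call $n\ge1$ a \emph{good time} for $x\in X$ if $f^nx\in Y$ and the pullback of order $n$ containing $x$ is univalent. Let $\varphi(x)\le\infty$ be the first good time, and put $F=f^\varphi$ and $\varphi_n=\sum_{j<n}\varphi\circ F^j$. If $n$ is good for $x$, then $n-t$ is good for $f^tx$ for all $0\le t<n$. If $n$ is good for $x$ and $n'$ is good for $f^nx$, then $n+n'$ is good for $x$, because a pullback that meets $U$ lies in $U$. Hence the good times of $x$ are exactly $\varphi_1(x),\varphi_2(x),\dots$

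For $x\in Y$ with $\varphi(x)<\infty$, let $a$ be the component of $f^{-\varphi(x)}Y$ containing $x$. It is a pullback of order $\varphi(x)+r_Y$. By~\eqref{eq-nest}, $a\subset Y$ and $\varphi$ is constant on $a$. These intervals form a disjoint family $\alpha$, and $F:a\to Y$ is a diffeomorphism for each $a\in\alpha$. An \emph{$n$-cylinder} is an interval $[a_1\dots a_n]=\bigcap_{j<n}F^{-j}a_{j+1}$; the only $0$-cylinder is $Y$. Let $s(y,y')$ be the largest $n$ such that $y,y'$ lie in one $n$-cylinder, and put $\theta=2^{-1/2}$.

\begin{lemma}\label{lemma-GM}
Almost every $x\in X$ has infinitely many good times. The map $F:Y\to Y$ is Gibbs Markov with onto branches: $n$-cylinders have length at most $2^{-n}$, and
\[
\big|\log|DF(y)/DF(y')|\big|\le C\theta^{s(y,y')}\qquad\text{for all }y,y'\in a,\ a\in\alpha .
\]
If $f$ is topologically mixing, then $\gcd\{\varphi|_a:a\in\alpha\}=1$.
\end{lemma}

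The proof is given in Section~\ref{sec-lemmas}. Let $\B_\theta$ be the space of Lipschitz functions on $Y$ for the distance $\theta^{s(y,y')}$. It contains the functions that are Lipschitz in the usual sense. As for any such Gibbs Markov map~\cite[Chapter 4]{Aaronson}, $F$ preserves an ergodic probability measure $\mu_0=h_0m$ with $h_0,1/h_0\in\B_\theta$. We define $\mu$ and $\rho_A$ by~\eqref{eq-mu}. Thus $\mu$ is the projection to $X$ of the invariant measure of the tower over $F$ with height $\varphi$. It is $f$-invariant and absolutely continuous.

\section{Results for the map $f$ under the assumptions of Section~\ref{sec-frame}}\label{sec-results}

Assumptions (A0) and (A1) are in force throughout this section.

\begin{thm}[reinduce time]\label{thm-rho}
For every $\eps>0$ there are a compact set $A\subset X$ with $m(X\setminus A)<\eps$ and constants $C,c>0$ such that
\[
\mu_0(\rho_A>k)\le C\exp\big(-e^{c\sqrt k}\big)\qquad\text{for all }k\ge0 .
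\]
Moreover, if $E\subset Y$ and $\mu_0(E)\le p\le1/16$, then $\int_E\rho_A\,d\mu_0\le Cp\,(\log\log(1/p))^2$.
\end{thm}

\begin{thm}[invariant measure]\label{thm-acim}
The measure $\mu$ is $\sigma$-finite, conservative, ergodic and equivalent to $m|_X$. Up to a constant factor it is the only acim of $f$ on $X$.
\end{thm}

Let $L$ be the transfer operator of $f$ with respect to $\mu$, and let $h=d\mu/dm$. We write the correlation function as
\[
\Cor_n(v,w):=\int_Xv\cdot w\circ f^n\,dm=\int_X(v/h)\cdot w\circ f^n\,d\mu .
\]
The next result needs no assumption on the tail of $\varphi$.

\begin{thm}[upper and lower bounds]\label{thm-sums}
There is a sequence $a_n$ with
\[
1-o(1)\le\frac{a_n}{n}\sum_{j<n}\mu_0(\varphi>j)\le2+o(1)
\]
such that $a_n^{-1}\sum_{k<n}L^ku\to\int u\,d\mu$ almost everywhere, for all $u\in L^1(\mu)$. Moreover,
\[
\lim_{n\to\infty}\frac1{a_n}\sum_{k<n}\Cor_k(v,w)=\int v\,dm\int w\,d\mu\qquad\text{for all }v\in L^\infty(m),\ w\in L^1(\mu).
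\]
\end{thm}

In the last two theorems, $f$ is topologically mixing on $X$, the set $A$ is as in Theorem~\ref{thm-rho}, and $w$ is bounded and vanishes outside $A$. By $v\in\Lip(Y)$ we mean that $v$ is Lipschitz on $Y$ and vanishes outside $Y$.

\begin{thm}[finite measure]\label{thm-finite}
Suppose that $\mu_0(\varphi>n)=O(n^{-\beta})$ with $\beta>1$, and let $\bar\varphi=\int\varphi\,d\mu_0=\mu(X)$. Let $\xi_n$ be $n^{-\beta}$, $n^{-2}\log n$ or $n^{2-2\beta}$ according as $\beta>2$, $\beta=2$ or $\beta<2$. Then for $v\in\Lip(Y)$,
\[
\Cor_n(v,w)=\Big(\frac1{\bar\varphi}+\frac1{\bar\varphi^2}\sum_{j>n}\mu_0(\varphi>j)\Big)\int v\,dm\int w\,d\mu+O\big(\xi_n+n^{-\beta}(\log\log n)^2\big).
\]
\end{thm}

\begin{thm}[infinite measure]\label{thm-infinite}
Let $\beta\in(1/2,1)$.
\begin{itemize}
\item[a)] If $\mu_0(\varphi>n)=\ell(n)n^{-\beta}$ with $\ell$ slowly varying, then for all Riemann integrable $v$ on $X$,
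\[
\lim_{n\to\infty}\ell(n)n^{1-\beta}\Cor_n(v,w)=\frac{\sin\pi\beta}{\pi}\int v\,dm\int w\,d\mu .
\]
\item[b)] Suppose that $\mu_0(\varphi>n)=cn^{-\beta}+O(n^{-2\beta})$ with $c>0$, and let $q$ be the largest integer with $q(1-\beta)<\beta-1/2$. There are constants $d_1,\dots,d_q$ such that for $v\in\Lip(Y)$,
\[
\Cor_n(v,w)=\sum_{i=1}^qd_in^{i(\beta-1)}\int v\,dm\int w\,d\mu+O(n^{1/2-\beta}).
\]
\end{itemize}
\end{thm}

\section{Proofs of the main results: previous and new ingredients}\label{sec-proofs}

\subsection{Previous ingredients}

Let $R$ be the transfer operator of $(F,\mu_0)$ and put $\Pi u=\int u\,d\mu_0$. Define $R_nu=R(1_{\{\varphi=n\}}u)$, $T_0=\mathrm{Id}$ and $T_n=\sum_{j=1}^nR_jT_{n-j}$. We use two known results on Gibbs Markov maps with onto branches and a return time that is constant on each branch.

\begin{lemma}[{\cite{ADU}, \cite[Section 3.7]{Aaronson}}]\label{lemma-DK}
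Let $a_n=\sum_{k<n}\int T_k1\,d\mu_0$. Then $a_n\to\infty$ and $a_n^{-1}\sum_{k<n}T_k1\to1$ in $L^\infty(\mu_0)$.
\end{lemma}

\begin{lemma}[{\cite{Gouezel}, \cite[Theorems 2.1 and 9.1]{MT}}]\label{lemma-renewal}
Suppose that $\gcd\{\varphi|_a\}=1$. Under the tail assumptions of Theorems~\ref{thm-finite}, \ref{thm-infinite}~a) and~\ref{thm-infinite}~b) respectively, we have in operator norm on $\B_\theta$:
\begin{itemize}
\item[i)] $T_n=t_n\Pi+O(\xi_n)$, where $t_n=\bar\varphi^{-1}+\bar\varphi^{-2}\sum_{j>n}\mu_0(\varphi>j)$;
\item[ii)] $T_n=t_n\Pi+o(t_n)$, where $t_n=\pi^{-1}\sin(\pi\beta)\,n^{\beta-1}/\ell(n)$;
\item[iii)] $T_n=t_n\Pi+O(n^{1/2-\beta})$, where $t_n=\sum_{i=1}^qd_in^{i(\beta-1)}$ for some constants $d_i$.
\end{itemize}
\end{lemma}

\subsection{New ingredients: estimates related to the children of $U$}\label{subsec-new}

A \emph{child} at $c\in\Cr$ is a pullback $W\ni c$ whose chain $W=P_0,\dots,P_s=U$ satisfies $P_i\cap\Cr=\emptyset$ for $i\ge1$. List the children at $c$ as $W^c_1,W^c_2,\dots$ by increasing order $1\le s^c_1<s^c_2<\cdots$. The list may be finite or empty. By~\eqref{eq-nest}, $W^c_1\supset W^c_2\supset\cdots$. We call $k$ the \emph{rank} of $W^c_k$. For $y\in Y$ with $\varphi(y)<\infty$, the \emph{depth} of its excursion is
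\[
d(y):=\max\{k:f^iy\in W^c_k\text{ for some }c\in\Cr\text{ and }0\le i<\varphi(y)\},
\]
with $d(y)=0$ if there is no such $k$. By~\eqref{eq-nest},
\begin{equation}\label{eq-order}
\text{a univalent pullback that meets a child has higher order than that child.}
\end{equation}
In particular $d(y)<\varphi(y)$.

For a child $W$ with chain $P_0,\dots,P_s$ and for $n\ge0$, define
\[
\Sigma_n(W):=\{x\in Y:\varphi_n(x)<s\text{ and }x\in P_{s-\varphi_n(x)}\}.
\]
These are the points whose first $n$ excursions follow the final part of the chain of $W$. The next two lemmas are proved in Section~\ref{sec-lemmas}.

\begin{lemma}\label{lemma-depth}
There are $C>0$ and $\lambda\in(0,1)$ such that $\mu_0(d\ge k)\le C\lambda^k$ for all $k$.
\end{lemma}

\begin{lemma}\label{lemma-shadow}
There are $C>0$ and $\sigma>1$ such that $\mu_0(\Sigma_n(W))\le C\sigma^{-2n}$ for all children $W$ and all $n\ge0$.
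\end{lemma}

\subsection{Proofs of Theorem~\ref{thm-rho} and Theorem~\ref{thm-acim}}

\begin{proof}[Proof of Theorem~\ref{thm-rho}]
We work on the forward invariant, full measure set of points with infinitely many good times. Let $B_n$ be the union of the sets $\Sigma_n(W)$ over all children $W$ of rank at most $\sigma^n$. There are at most $b\sigma^n$ such children, so $\mu_0(B_n)\le Cb\sigma^{-n}$ by Lemma~\ref{lemma-shadow}. Given integers $N,M\ge1$, let $A_0$ be the set of $x\in Y$ such that
\begin{itemize}
\item[(1)] $x\notin B_n$ for all $n\ge N$;
\item[(2)] $d(F^jx)\le\max\{N,j\}$ for all $j\ge0$;
\item[(3)] $\varphi_N(x)\le M$.
\end{itemize}
By Lemma~\ref{lemma-depth} and the invariance of $\mu_0$, the set where (1) or (2) fails has measure $\ll\sigma^{-N}+N\lambda^N$. Fix $N$ so large that this measure is below $1/4$ and that $\sigma^n\ge(n+1)^2$ for all $n\ge N$. Then fix $M$ so that $\mu_0(A_0)\ge1/2$. Write $\rho=\rho_{A_0}$.

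\emph{Claim. For each $y\in Y$, either $\rho(y)\le M+1$, or there are $x\in A_0$ and $n\ge N$ such that}
\begin{equation}\label{eq-claim}
d(y)>\sigma^n\qquad\text{and}\qquad\rho(y)\le1+\sum_{j=0}^n\rho(F^jx).
\end{equation}

Suppose that $\rho(y)>M+1$. Let $t\ge1$ be minimal with $x:=f^ty\in A_0$; then $t<\varphi(y)$. Since $\varphi(y)-t$ is a good time for $x$, we have $\varphi(y)=t+\varphi_{n+1}(x)$ for some $n\ge0$. This gives the second inequality in~\eqref{eq-claim}. It also gives $\rho(y)\le1+\varphi_{n+1}(x)$, so $n\ge N$ by (3).

Put $t'=t+\varphi_n(x)$. Then $f^{t'}y=F^nx\in Y$, but $t'<\varphi(y)$, so $t'$ is not a good time for $y$. Hence the chain $P_0,\dots,P_{t'}$ of the pullback of order $t'$ containing $y$ meets $\Cr$. Let $i$ be the largest index with $P_i\cap\Cr\ne\emptyset$. As $\varphi_n(x)$ is good for $x$, the pullback $P_t$ is univalent, so $i<t$. Thus $W=P_i$ is a child. Its rank is at most $d(y)$, because $f^iy\in W$. Its chain contains $P_t$, which has order $\varphi_n(x)$ and contains $x$. Therefore $x\in\Sigma_n(W)$. By (1), the rank of $W$ exceeds $\sigma^n$. This proves the claim.

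We now show by induction on $d(y)$ that $\rho(y)\le(M+1)\max\{1,d(y)\}$. We may assume that~\eqref{eq-claim} holds. By (2), we have $d(F^jx)\le n<d(y)$ for $0\le j\le n$. The induction hypothesis gives
\[
\rho(y)\le1+(n+1)(M+1)n\le(M+1)(n+1)^2\le(M+1)\sigma^n<(M+1)d(y).
\]
This completes the induction. The same line shows that $\rho(y)\le(M+1)(n+1)^2$ with $n<\log_\sigma d(y)$. So in all cases $\rho\ll(\log(2+d))^2$.

Since $F$ is ergodic, almost every orbit in $X$ enters $A_0$. Hence there are $l$ and a compact set $A\subset\bigcup_{i\le l}f^{-i}A_0$ with $m(X\setminus A)<\eps$. Since $\rho_{f^{-i}A_0}\le\rho+i$, we obtain
\begin{equation}\label{eq-rhod}
\rho_A\le(l+1)(\rho+l)\ll(\log(2+d))^2 .
\end{equation}
The tail estimate follows from~\eqref{eq-rhod} and Lemma~\ref{lemma-depth}. For the last statement, take $D\ll\log(1/p)$ such that $\int_{\{d>D\}}\rho_A\,d\mu_0\le p$, which is possible by Lemma~\ref{lemma-depth}. On $E\cap\{d\le D\}$ use~\eqref{eq-rhod}.
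\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-acim}]
By Theorem~\ref{thm-rho}, there are sets $A$ with $\mu(A)=\int\rho_A\,d\mu_0<\infty$ and $m(X\setminus A)$ arbitrarily small. As $\mu$ is absolutely continuous, it is $\sigma$-finite. By (P1), $X=Y\cup\dots\cup f^NY$ for some $N$. Since $f$ is Lipschitz, $h_0$ is bounded below and $\mu\ge\mu_0$ is invariant,
\begin{equation}\label{eq-dom}
m|_X\le C\sum_{i\le N}f^i_*\mu_0\le C(N+1)\mu .
\end{equation}
So $\mu$ is equivalent to $m|_X$. The tower over the ergodic probability preserving map $F$ is conservative and ergodic, and both properties pass to its factor $(f,\mu)$. A conservative ergodic map has at most one acim up to a constant factor~\cite[Theorem 1.5.6]{Aaronson}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm-sums}, \ref{thm-finite} and~\ref{thm-infinite}}

For $w$ on $X$, define $w_j=1_{\{\varphi>j\}}\,w\circ f^j$ on $Y$. Then $\sum_j\int w_j\,d\mu_0=\int w\,d\mu$. Splitting each orbit at the last of the times $\varphi_0,\varphi_1,\dots$ that does not exceed $n$ gives
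\begin{equation}\label{eq-last}
\int_Yu\cdot w\circ f^n\,d\mu_0=\sum_{j=0}^n\int_Yw_j\,T_{n-j}u\,d\mu_0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-sums}]
Take $a_n$ as in Lemma~\ref{lemma-DK}. Let $a_n^-$ and $a_n^+$ be the essential infimum and supremum of $\sum_{k<n}T_k1$. Then $a^\pm_{n+j}/a_n\to1$ for each fixed $j\in\mathbb Z$. Summing~\eqref{eq-last} with $u=w=1$ over the first $n$, respectively $2n$, times gives
\[
n\le a_n^+\sum_{j<n}\mu_0(\varphi>j)\qquad\text{and}\qquad a_n^-\sum_{j<n}\mu_0(\varphi>j)\le2n .
\]
These are the bounds on $a_n$.

Since $\mu$ is $\sigma$-finite, the measures $f^j_*(\mu_0|_{\{\varphi>j\}})$ have densities $g_j$ with respect to $\mu$, and $\sum_jg_j=1$ almost everywhere. Applying~\eqref{eq-last} with $u=1$ and arbitrary $w\ge0$ shows that for $l<n$,
\[
a^-_{n-l}\sum_{j\le l}g_j\le\sum_{k<n}L^kg_0\le a_n^+\qquad\text{almost everywhere.}
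\]
Hence $a_n^{-1}\sum_{k<n}L^kg_0\to1=\int g_0\,d\mu$ almost everywhere and boundedly. Hurewicz's ratio ergodic theorem~\cite[Section 2.2]{Aaronson} extends the almost everywhere convergence to all $u\in L^1(\mu)$. If $v$ is bounded, then $|v/h|\ll\sum_{i\le N}L^ig_0$ by~\eqref{eq-dom}. So the convergence for $u=v/h$ is bounded as well, and we can integrate it against $w\in L^1(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-finite} and~\ref{thm-infinite}]
Let $v\in\Lip(Y)$. Put $u=v/h_0\in\B_\theta$ and $e_j=\int|w_j|\,d\mu_0$. Then
\[
E_n:=\sum_{j>n}e_j\le\|w\|_\infty\int_{\{\varphi>n\}}\rho_A\,d\mu_0 .
\]
By Theorem~\ref{thm-rho}, $E_n\ll n^{-\beta}(\log\log n)^2$ whenever $\mu_0(\varphi>n)\ll n^{-\beta}$. Let $t_n$ be as in Lemma~\ref{lemma-renewal}, and put $\eps_n=\max_{n/2\le k\le n}\|T_k-t_k\Pi\|$. The sequences $t_n$ and $\|T_n\|$ are bounded, so splitting~\eqref{eq-last} at $j=n/2$ gives
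\[
\Big|\Cor_n(v,w)-t_n\int v\,dm\int w\,d\mu\Big|\ll\eps_n+E_{\lfloor n/2\rfloor}+\sum_{j\le n/2}e_j|t_{n-j}-t_n| .
\]
In case i), $|t_{n-j}-t_n|\ll jn^{-\beta}$ for $j\le n/2$, and $\sum_jje_j=\sum_kE_k<\infty$. This proves Theorem~\ref{thm-finite}. In case iii), $|t_{n-j}-t_n|\ll jn^{\beta-2}$ for $j\le n/2$, and $\sum_{j\le n}je_j\le\sum_{k<n}E_k\ll n^{1-\beta}(\log\log n)^2$. This proves Theorem~\ref{thm-infinite}~b).

In case ii), $E_{\lfloor n/2\rfloor}=o(t_n)$ because $\beta>1/2$, and the last sum is $o(t_n)$ by dominated convergence. This proves Theorem~\ref{thm-infinite}~a) for $v\in\Lip(Y)$. We may assume that $w\ge0$. Approximation from above and below then extends the result to Riemann integrable $v$ that vanish outside $Y$. For general $v$, take $N$ with $f^NY=X$. Choose finitely many intervals $J_i\subset Y$ on which $f^N$ is monotone and whose images partition $X$ up to a finite set. The function $\tilde v=\sum_i1_{J_i}|Df^N|\,v\circ f^N$ is Riemann integrable, has the same integral as $v$, and satisfies $\Cor_n(v,w)=\Cor_{n+N}(\tilde v,w)$.
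\end{proof}

\section{Proofs of the lemmas used in the proof of Theorem~\ref{thm-rho}}\label{sec-lemmas}

\subsection{Good times after a first entry}

Call a chain $P_0,\dots,P_n$ \emph{simple} if there is $t\le n$ such that $P_0,\dots,P_t$ are pairwise disjoint and $P_i\cap\Cr=\emptyset$ for $i>t$. In a simple chain, each point of $\Cr$ lies in at most one $P_i$, and $\sum_i|P_i|^2\le3$ by Lemma~\ref{lemma-U}~a).

The map $f^n$ on $P_0$ need not have Koebe space. We therefore keep track of densities near the endpoints. A measurable set $S$ is \emph{$\eta$-thick} in a pullback $P$ if $m(S\cap J)\ge\eta|J|$ for every end $J$ of $P$. No pullback is a whole component of $X$, so $P$ is one of its own ends.

\begin{lemma}\label{lemma-thick}
For each $\eta\in(0,1]$ there is $\eta'>0$ with the following property. If $P_0,\dots,P_n$ is a simple chain and $S$ is $\eta$-thick in $U$, then $f^{-n}S$ is $\eta'$-thick in $P_0$.
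\end{lemma}

\begin{proof}
The map $f^n:P_0\to U$ is a composition of at most $b$ single steps $f:P_i\to P_{i+1}$ and at most $b+1$ diffeomorphisms $G=f^{i'-i}:P_i\to P_{i'}$ between open intervals. It suffices to treat one map of each kind.

If $J$ is an end of $P_i$, then $fJ$ is an end of $P_{i+1}$. So if $S$ is $\eta$-thick in $P_{i+1}$, then
\[
\eta|fJ|\le m(S\cap fJ)\le\sup_J|Df|\;m(f^{-1}S\cap J).
\]
By (P3), $f^{-1}S$ is $\eta/C_1$-thick in $P_i$.

Now let $S$ be $\eta$-thick in $P_{i'}$, and rescale $P_{i'}$ to $(0,1)$. Put $\zeta=\eta/2$, and cut $(0,1)$ into pieces at the points $\zeta^k/2$ and $1-\zeta^k/2$, $k\ge0$. By thickness, $S$ has density at least $\zeta$ in each piece. The lengths of two adjacent pieces differ at most by a factor $1/\zeta$, and their union $Q$ satisfies $\dist(Q,\{0,1\})\ge\zeta^2|Q|$. By (P4), $G$ has distortion at most $K=(1+\zeta^{-2})^2e^{3C_0}$ on $G^{-1}Q$.

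An end of $(0,1)$ consists of whole pieces and of part of at most one further piece, which is adjacent to a whole one. In the preimage of each whole piece, $G^{-1}S$ has density at least $\zeta/K$. The preimage of the further piece is at most $K/\zeta$ times as long as that of its neighbour. Hence $G^{-1}S$ is thick in $P_i$ with constant $(\zeta/K)/(1+K/\zeta)$.
\end{proof}

\begin{lemma}\label{lemma-escape}
There are $\eta_0>0$ and $j_0\in\mathbb N$ with the following property. For every simple chain $P_0,\dots,P_n$, there is a subset of $P_0$ of measure at least $\eta_0|P_0|$ on which every point $x$ has a good time $n'>n$ with
\[
\#\{n<i\le n':f^ix\in U\}<j_0 .
\]
\end{lemma}

\begin{proof}
Let $\delta$ and $n_0$ be as in Lemma~\ref{lemma-U}~c). By Lemma~\ref{lemma-U}~b), there is a finite family $\mathcal Q$ of univalent pullbacks of positive order such that every interval in $X$ of length $\delta/(b+1)$ contains a member of $\mathcal Q$. Choose $j_0$ larger than the sum of $n_0$ and the highest order in $\mathcal Q$.

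Put $Z=\{f^{n-i}c:0\le i\le n,\ c\in P_i\cap\Cr\}$, so that $\#Z\le b$. Let $S$ be the set of $y\in U$ that have a good time $k'$ such that the pullback of order $k'$ containing $y$ avoids $Z$, and such that fewer than $j_0$ of the points $fy,\dots,f^{k'}y$ lie in $U$.

Let $J$ be an end of $U$, and take $k$ as in Lemma~\ref{lemma-U}~c). The set $f^kJ\setminus f^k(Z\cap J)$ contains some $Q\in\mathcal Q$, of order $q$, say. Then $(f^k|_J)^{-1}Q$ is a univalent pullback of order $k+q$ that avoids $Z$. Its subinterval $(f^k|_J)^{-1}(Q\cap f^{-q}Y)$ lies in $S$ and has length at least $\frac12|J|\,|Q\cap f^{-q}Y|$. Since $\mathcal Q$ is finite, $S$ is $\eta$-thick in $U$ for some $\eta>0$ that does not depend on the chain. By Lemma~\ref{lemma-thick}, $m(P_0\cap f^{-n}S)\ge\eta_0|P_0|$ with $\eta_0=\eta'$.

Let $x\in P_0\cap f^{-n}S$, let $k'$ be the good time of $f^nx$ from the definition of $S$, and put $n'=n+k'$. Consider the chain $P'_0,\dots,P'_{n'}$ with $x\in P_0'$. The pullback $P'_n$ is univalent and avoids $Z$. For $i\le n$ we have $P'_i\subset P_i$ by~\eqref{eq-nest}. A point $c\in P'_i\cap\Cr$ would therefore give $f^{n-i}c\in P'_n\cap Z$. So the chain is univalent, and $n'$ is good for $x$.
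\end{proof}

\subsection{Proof of Lemma~\ref{lemma-GM}}

Let $\mathcal D$ be the set of points with dense orbit in $X$, and let $x\in\mathcal D$. Take a univalent pullback $W$ of high order. The first entry of $x$ into $W$ gives a simple chain with $x\in P_0$, by~\eqref{eq-disjoint}. The interval $P_0$ is as short as we like, and $\varphi<\infty$ on a proportion $\eta_0$ of it, by Lemma~\ref{lemma-escape}. So $x$ is not a density point of $\{\varphi=\infty\}$, and thus $m(\mathcal D\cap\{\varphi=\infty\})=0$. Since $f(\mathcal D)\subset\mathcal D$, almost every point of $\mathcal D$ has infinitely many good times.

By (A1), one such point is a density point of $\mathcal D$. It lies in arbitrarily short intervals that are mapped onto $Y$ with uniformly bounded distortion, by (P4) and Lemma~\ref{lemma-U}~a). Hence $m(Y\setminus\mathcal D)=0$, and then $m(X\setminus\mathcal D)=0$ by (P1). This proves the first statement.

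Cylinders are univalent pullbacks, so Lemma~\ref{lemma-U}~a) shows that $n$-cylinders have length at most $2^{-n}$. Let $y,y'\in a\in\alpha$, and put $r=|Fy-Fy'|\le2^{1-s(y,y')}$. The distortion of $F$ on $a$ is uniformly bounded, so we may assume that $r$ is small. Let $P_0\supset a$ be the pullback of order $\varphi|_a$, with chain $(P_i)$. Let $P'\subset P_0$ be the interval that is mapped onto the $\sqrt r$-neighbourhood of $[Fy,Fy']$. Applying (P4) on a fixed neighbourhood of $\overline Y$ gives $|f^iP'|\ll\sqrt r\,|P_i|$, so $\sum_i|f^iP'|^2\ll r$. Now (P4), applied to $P'$ with $\tau=r^{-1/2}$, gives
\[
\big|\log|DF(y)/DF(y')|\big|\ll\sqrt r\ll\theta^{s(y,y')} .
\]

If $f$ is topologically mixing, then by Lemma~\ref{lemma-U}~b) there are subintervals of $Y$ with good times $n$ and $n+1$. Both numbers are sums of values of $\varphi$, so the greatest common divisor is $1$. \qed

\subsection{Proof of Lemma~\ref{lemma-depth}}

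Fix $c\in\Cr$ and omit it from the notation. Put
\[
H_k=\{x\in Y:f^ix\in W_k\text{ for some }0\le i<\varphi(x)\},
\]
with $H_k=\emptyset$ if there is no child of rank $k$. These sets decrease with $k$. It suffices to prove
\begin{equation}\label{eq-H}
m(H_{k+j_0})\le(1-\eta_0)\,m(H_k)\qquad\text{for all }k\ge r_Y .
\end{equation}

Let $x\in H_k$ first enter $W_k$ at time $t<\varphi(x)$, and let $P_0$ be the pullback of order $n=t+s_k$ containing $x$. By~\eqref{eq-disjoint}, its chain is simple and all points of $P_0$ first enter $W_k$ at time $t$. Since $n\ge r_Y$, we have $P_0\subset Y$. Any $a\in\alpha$ with $\varphi|_a\le t$ is a pullback of order at most $t+r_Y\le n$. If it met $P_0$, it would contain $x$, which is impossible. So $\varphi>t$ on $P_0$, and $H_k$ is a disjoint union of such intervals $P_0$.

Let $x'\in P_0$ and $n'$ be as in Lemma~\ref{lemma-escape}. We show that $x'\notin H_{k+j_0}$, which proves~\eqref{eq-H}. Otherwise $f^ix'\in W_{k+j_0}$ for some $i<\varphi(x')\le n'$, and necessarily $i\ge t$. The point $f^ix'$ lies in a univalent pullback of order $n'-i$, so $i+s_{k+j_0}<n'$ by~\eqref{eq-order}. It also lies in $W_l$ for $k<l\le k+j_0$. Hence the orbit of $x'$ visits $U$ at the $j_0$ times $i+s_l$, and these satisfy
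\[
n=t+s_k<i+s_l<n' .
\]
This contradicts Lemma~\ref{lemma-escape}. \qed

\subsection{Proof of Lemma~\ref{lemma-shadow}}

Let $P_0,\dots,P_s$ be the chain of $W$. Each $\Sigma_n(W)$ is a union of $n$-cylinders, and
\[
\Sigma_{n+2}(W)\subset F^{-2}\Sigma_n(W).
\]
Since cylinders shrink, $\alpha$ has two distinct elements $a,a'$. Let $\omega\subset\Sigma_n(W)$ be an $n$-cylinder. The $(n+2)$-cylinders $[aa'\omega]$ and $[a'a\omega]$ are disjoint, $\varphi_{n+2}$ takes the same value $q$ on both, and $f^q$ maps each of them onto $Y$. If both were in $\Sigma_{n+2}(W)$, then $q<s$ and both would lie in $P_{s-q}$. This is impossible, as $f^q$ is injective on $P_{s-q}$.

By bounded distortion, each of the two cylinders has measure at least $\kappa\mu_0(\omega)$, where $\kappa>0$ depends only on $F$, $a$ and $a'$. Since $\mu_0(F^{-2}\omega)=\mu_0(\omega)$, summing over $\omega$ gives
\[
\mu_0(\Sigma_{n+2}(W))\le(1-\kappa)\,\mu_0(\Sigma_n(W)).
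\]
The lemma follows with $\sigma=(1-\kappa)^{-1/4}$. \qed

\section{Quadratic maps and general smooth interval maps}\label{sec-examples}

We now drop (A1), using the known description of typical orbits (\cite{BL} in the $S$-unimodal case, \cite{vSV} in general). If $f$ satisfies (A0), then for almost every $x$ the set $\omega(x)$ is a periodic orbit, a finite union of intervals, or one of finitely many Cantor sets of zero Lebesgue measure.

\begin{cor}\label{cor-all}
Let $f$ satisfy (A0). Then the restriction of $m$ to the set $\{x:x\in\omega(x)\}$ of recurrent points is equivalent to a $\sigma$-finite $f$-invariant measure. In particular, if $f$ is conservative with respect to $m$ on a forward invariant set, then it has an acim equivalent to $m$ on that set.
\end{cor}

\begin{proof}
By the description above, almost every recurrent point is periodic or has a dense orbit in a finite union of intervals $X$. Distinct such sets $X$ have disjoint interiors, so there are at most countably many. Those that fail (A1) contribute a null set, and Theorem~\ref{thm-acim} applies to the others. On the set $\Omega_n$ of points of minimal period $n$, the measure $\sum_{i<n}f^i_*(m|_{\Omega_n})$ is finite, invariant and equivalent to $m|_{\Omega_n}$. All these measures are mutually singular, and their sum has the required properties.

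For the second statement, conservativity implies that almost every point of the given set is recurrent. A forward invariant set is invariant modulo null sets for a conservative measure, so we can restrict the measure just constructed.
\end{proof}

Lyubich~\cite{Lyubich} proved that a quadratic map that is at most finitely renormalizable has no Cantor attractor. If moreover all its periodic orbits are repelling, then $\omega(x)$ is the same finite union of intervals for almost every $x$, so (A1) holds. Theorems~\ref{thm-acim} and~\ref{thm-sums} give the following.

\begin{cor}\label{cor-quadratic}
Let $f(x)=ax(1-x)$ with $0<a\le4$. Then $f$ has a non-repelling periodic orbit, or $f$ is infinitely renormalizable, or $f$ preserves a conservative, ergodic, pointwise dual ergodic acim whose support is a finite union of intervals.
\end{cor}

\begin{remark}
We do not determine the tail of $\varphi$, and its regularity in Theorems~\ref{thm-finite} and~\ref{thm-infinite} remains a hypothesis. Non-flatness is used in an essential way, through (P3), in the proof of Lemma~\ref{lemma-depth}. We make no claim about maps with flat critical points.
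\end{remark}

\appendix
\section{Choosing the nice interval}

Here we prove Lemma~\ref{lemma-U}. Let $\Lambda=\max\{1,\sup|Df|\}$. We use twice the following elementary fact.
\begin{itemize}
\item[$(*)$] Let $e$ be a point that is eventually mapped to a regular periodic point, and let $\delta>0$ be sufficiently small. For each interval $J\subset X$ with endpoint $e$ and $|J|\le\delta$, there is $k\ge0$ such that $J,\dots,f^kJ$ avoid $\Cr$ and have length at most $\delta$, the distortion of $f^k$ on $J$ is at most $2$, and $|f^kJ|\ge\delta/\Lambda$.
\end{itemize}
To see this, let $k+1$ be the first time at which the length exceeds $\delta$. The orbit of $e$ is finite and avoids $\Cr$. The lengths grow geometrically up to time $k$, so their sum is $O(\delta)$.

\medskip\noindent\emph{Construction.}
Fix a regular periodic point $p$, of minimal period $r$. By (P2), we can choose two regular periodic orbits, different from that of $p$, such that the component $V\ni p$ of their complement is as short as we like. This interval is nice. If it is short enough, the inverse branch $g$ of $f^r$ that fixes $p$ is a contraction on $V$, and $V_1:=gV\subset V$ by~\eqref{eq-nest} applied to $V$. We may also assume that the closures of $V$ and of the intervals $f^iV_1$, $0<i<r$, are pairwise disjoint and avoid $\Cr$.

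By (P1), there are $z\in V\setminus\overline{V_1}$ and $N\ge1$ with $f^Nz=p$. The point $z$ is not periodic, and its orbit avoids $\Cr$. Let $U_j$ be the component of $f^{-N}(g^jV)$ containing $z$, and put $N_j=N+rj$. The intervals $U_j$ shrink to $z$. For large $j$:
\begin{itemize}
\item $\overline{U_j}\subset V\setminus V_1$ and $|U_j|<\gamma$;
\item $f^{N_j}:U_j\to V$ is a diffeomorphism whose distortion is bounded by a constant $K_0$ independent of $j$;
\item $U_j$ is nice, because $V$ is nice;
\item $f^iU_j\cap U_j=\emptyset$ for $0<i<N_j$. For $i\le N$ this holds because $z$ is not periodic. For $N<i<N_j$ it holds because $f^iU_j\subset V_1\cup\dots\cup f^{r-1}V_1$.
\end{itemize}
Let $\eta_j$ be the supremum of the lengths of the intervals $D\subset X$ with $f^nD\subset U_j$ for some $n\ge0$. By (P1), $\eta_j\to0$.

Put $K=25e^{2C_0}$. We claim that for $U=U_j$ with $j$ large,
\begin{equation}\label{eq-inside}
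|Q|\le\frac1{2K}\dist(Q,\partial U)\quad\text{for each interval $Q\subset U$ with $f^nQ\subset U$ for some $n\ge1$.}
\end{equation}
Fix $\delta<\frac12\dist(z,X\setminus V)$ such that $(*)$ holds at both endpoints of $V$. For such an interval $Q$ we have $n\ge N_j$, so $D=f^{N_j}Q\subset V$ has a forward image in $U_j$. Let $e$ be an endpoint of $V$ nearest to $D$, and let $J\subset V$ be the smallest interval with endpoint $e$ that contains $D$. Thus $|J|=|D|+\dist(D,\partial V)$.

If $|J|>\delta$, then $|D|/|J|\le\eta_j/\delta$. Otherwise take $k$ from $(*)$. The intervals $J,\dots,f^kJ$ lie within $\delta$ of the orbit of $e$, so they miss $U_j$ when $j$ is large. Hence $f^kD$ still has a forward image in $U_j$, and
\[
|D|/|J|\le2|f^kD|/|f^kJ|\le2\Lambda\eta_j/\delta .
\]
Since $|Q|/\dist(Q,\partial U_j)\le K_0|D|/\dist(D,\partial V)$, the claim follows. Fix such an interval $U=U_j$.

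\medskip\noindent\emph{Proof of a).}
First suppose that $P$ is a univalent pullback of order $n$ whose chain satisfies $\sum_i|P_i|^2\le2$, and let $P'\subset P$ be a pullback of higher order. Then~\eqref{eq-inside} applies to $Q=f^nP'$. Let $Q'$ be the neighbourhood of $Q$ of radius $\frac12\dist(Q,\partial U)$. By (P4) with $\tau=1/4$, the distortion of $f^n$ on $P\cap f^{-n}Q'$ is at most $K$. Hence
\begin{equation}\label{eq-half}
|P'|/|P|\le K|Q|/|Q'|\le1/2 .
\end{equation}

It remains to prove the bound $\sum_i|P_i|^2\le2$, which we do by induction on the order $n$ of the chain. The case $n=0$ is clear. For $0\le i\le n$, let $\nu(i)$ be the number of indices $i'>i$ with $P_{i'}\supset P_i$. The intervals $P_{i'}$ counted here are nested, by~\eqref{eq-nest}, and have order less than $n$. So~\eqref{eq-half} applies to each of them, and $|P_i|\le2^{-\nu(i)}$. Intervals $P_i$ with the same value of $\nu$ are pairwise disjoint, again by~\eqref{eq-nest}. Therefore $\sum_i|P_i|^2\le\sum_{\nu\ge0}2^{-\nu}=2$.

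\medskip\noindent\emph{Proof of b).}
By (P1), the interior of any interval $J$ contains a point $x$ with $f^nx=p$ for some $n$. The orbit of $x$ avoids $\Cr$ because $p$ is regular. The intervals $g^iU$ are univalent pullbacks of order $ri$, and they converge to $p$. Taking their preimages near $x$ gives univalent pullbacks in $J$ of order $n+ri$, for all large $i$. In the mixing case every large $n$ is possible, so we can use $n$ and $n+1$ with the same $i$.

\medskip\noindent\emph{Proof of c).}
The endpoints of $U$ are mapped to $\partial V$ at time $N_j$ and stay outside $V$ from then on. Take $\delta<\dist(U,X\setminus V)$ such that $(*)$ holds at both of them. If the end $J$ has $|J|>\delta$, take $k=0$. Otherwise take $k$ from $(*)$; then $f^iJ$ misses $U$ for $N_j\le i\le k$. So c) holds with $n_0=N_j$ and with $\delta/\Lambda$ in place of $\delta$. \qed

\end{document}
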